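# Localization and Poisson statistics for power-law random band matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study one-dimensional Gaussian band matrices whose variances decay like $W^{-1}(1+|x-y|/W)^{-1-\nu}$. For every $\nu>1$ and every bandwidth $W$ we prove pure point spectrum and Poisson statistics. For the complex model with $1<\nu<2$ we prove that bulk eigenvectors are localized on the scale $W^{\nu/(\nu-1)+\varepsilon}$, and that the bulk statistics are Poisson once the dimension exceeds this scale. This matches the known lower bound on the localization length. The same holds, with scale $W^{2+\varepsilon}$, for the standard real symmetric band matrix. The sharp results follow from a general theorem that deduces localization from an upper bound on quantum diffusion.

## 1. Introduction

### The model

A *domain* $\Lambda$ is an interval of $\mathbb Z$ or a ring $\mathbb Z_N$, with its distance $|x-y|$. Let $H_\Lambda$ be real symmetric or complex Hermitian, with independent centred Gaussian entries on and above the diagonal and $\mathbb E|H_{xy}|^2=S(|x-y|)$. Complex entries are circularly symmetric. We assume that, for some $1<\nu\le2$, some $A\ge1$ and an integer $W\ge1$,
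$$S(r)\le \frac AW\Big(1+\frac rW\Big)^{-1-\nu}\ \text{ for all } r,\qquad S(r)\ge\frac1{AW}\ \text{ for } r<W. \tag{1}$$
Faster decay is included by taking $\nu=2$. Put
$$\xi=W^{\nu/(\nu-1)}.$$

Mirlin, Fyodorov, Dittes, Quezada and Seligman [M+] predicted that the power-law model is delocalized for $\nu<1$, and localized for $\nu>1$ with localization length $\xi$. Khorunzhy and Kirsch [KK] computed the covariance of the resolvent far from the real axis and extrapolated it to the local scale. They found the prefactors $N^{1-1/\nu}/W$ and $\sqrt N/W$, which are of order one exactly when $N\asymp\xi$. The question behind their work is whether the local spectral properties really change at this scale.

### Previous results

*The delocalized side is known.* For short-range profiles, Yau and Yin [YY] and Erdős and Riabov [ER] proved delocalization and Wigner–Dyson statistics for $N\le W^{2-\varepsilon}$. For complex power-law matrices, Fan, Yang and Yin [FYY] proved that the bulk localization length is at least $\min(N,\xi)W^{-\varepsilon}$ when $N\le W^C$, and that the statistics are GUE in the delocalized regime.

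*On the localized side, the sharp results concern block tridiagonal matrices.* Drogin [Dr], building on Schenker [Sc], proved localization on the scale $W^2$, and listed the "proper" (non-block) band matrix as an open case. Fan and Zou [FZ] proved Poisson statistics for $W^2\log N\ll N$. Ghosal and Remy [GR] described the crossover at $N\asymp W^2$. These proofs use the nearest-neighbour block structure.

*For long-range hopping* of amplitude $|x-y|^{-s}$, which corresponds to $s=(1+\nu)/2$, localization at strong disorder goes back to Aizenman and Molchanov [AM]. At arbitrary disorder and with deterministic hopping, pure point spectrum was proved for $s>8$ by Jakšić and Molchanov [JM] and for $s>3/2$ by Jiang and Shi [JS]. A hierarchical analogue was treated in [vSW]. To my knowledge, no upper bound on the localization length of power-law band matrices with large $W$ was known.

### New results

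Let $(\lambda_k,u_k)$ be the normalized eigenpairs of $H_\Lambda$. Define
$$D_r(u)=\min_{x}\big\|u\,\mathbf 1_{\{|\cdot-x|>r\}}\big\|,\qquad \Pi_\Lambda=\sum_k\delta_{|\Lambda|(\lambda_k-E)} .$$
For $F=1$ or $F=D_r$, let $\rho_\Lambda(E;F)$ be the density of the measure $|\Lambda|^{-1}\mathbb E\sum_kF(u_k)\delta_{\lambda_k}$. It is continuous by Lemma 1. We write $\rho_\Lambda(E)=\rho_\Lambda(E;1)$, and $\rho_{sc},m_{sc}$ for the semicircle density and its Stieltjes transform.

**Theorem 1 (sharp scale).** Consider one of the following models, normalized by $\sum_{x\in\mathbb Z}S(|x|)=1$:

- (a) complex Hermitian, with $S(r)\propto(1+r/W)^{-1-\nu}$ and $1<\nu<2$;
- (b) real symmetric, with $S(r)\propto\mathbf 1_{r\le W}$, so that $\nu=2$ and $\xi=W^2$.

Fix $\kappa,\varepsilon>0$. There are $c,C>0$ such that the following hold for large $W$ and $|E|\le2-\kappa$.

1. For every finite domain and every $r\ge\xi W^\varepsilon$, we have $\rho_\Lambda(E;D_r)\le C(\xi/r)^c$.
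2. If $W\to\infty$ and $|\Lambda|\ge\xi W^\varepsilon$, then $\Pi_\Lambda$ converges in law to the Poisson process of intensity $\rho_{sc}(E)$.
3. Almost surely, $H_{\mathbb Z}$ has pure point spectrum in $(-2+\kappa,2-\kappa)$.

No upper bound on $|\Lambda|$ is needed. Together with [FYY], case (a) shows that for $\xi\le N\le W^C$ all but a vanishing fraction of the bulk eigenvectors have localization length $W^{\nu/(\nu-1)+o(1)}$. It also locates the transition from GUE to Poisson statistics at that scale.

Theorem 1 follows from a form of Thouless's criterion. Its hypothesis is an upper bound on quantum diffusion.

**(D)** For each $\tau>0$ and all large $W$, uniformly in $\xi\le N\le\xi W$, $|E|\le2-\kappa$ and $W^\tau/\xi\le\eta\le1$, the resolvent $G=(H_{\mathbb Z_N}-E-i\eta)^{-1}$ satisfies, with probability at least $1-\xi^{-2}$,
$$|G_{00}-m_{sc}(E+i\eta)|\le\frac1{\log W},\qquad \eta^2|G_{xy}|^2\le W^{\tau+\nu}|x-y|^{-1-\nu}\quad\text{for all }x\ne y.$$

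**Theorem 2 (diffusion bound implies localization).** Assume (1) and (D). In the complex case assume also that $S(r)\ge(AW)^{-1}(1+r/W)^{-1-\nu}$ for all $r$. Then conclusions 1–3 of Theorem 1 hold.

The last theorem needs no local law and covers the whole predicted localized phase.

**Theorem 3 (every bandwidth).** In either symmetry class, fix a profile with $S(0)>0$ and $S(r)=O(r^{-1-\nu})$ for some $\nu>1$. Then $H_{\mathbb Z}$ almost surely has pure point spectrum, and $\rho_\Lambda(E;D_r)\le Cr^{-c}$ uniformly in $\Lambda$ and locally uniformly in $E$. For every $E\in\mathbb R$, the limit $\rho(E)=\lim_{|\Lambda|\to\infty}\rho_\Lambda(E)$ exists, and $\Pi_\Lambda$ converges to the Poisson process of intensity $\rho(E)$.

We do not remove the factor $W^\varepsilon$ or optimize $c$. The sharp scale is not obtained for complex matrices with $\nu>2$. For real power-law matrices it is conditional on (D).

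### Method

The main step is Section 4. We add an absorbing potential and switch it off block by block, replacing it with a tiny Cauchy shift as in Lloyd's model [Ll]. The current absorbed from a fixed source is then a nonnegative supermartingale, and its relative fluctuation is a backscattering amplitude. The diffusion bound forces the current to be absorbed in the first absorbing block. Gaussian anticoncentration then shows that the amplitude is not small, so the current decays. The Cauchy shifts are removed in total variation.

Section 3 is a multiscale argument, in the spirit of [FS, vSW], which restores the long hops and passes to arbitrary volume. Section 5 proves Theorem 3.

### Theorem 2 implies Theorem 1

For model (a), the local law of [FYY] is as follows. Fix $c_0,\tau,\tau',D>0$, and let $W\ge N^{c_0}$, $|E|\le2-\kappa$ and $W^\tau/\min(\xi,N)\le\eta\le1$. Then for large $N$, with probability at least $1-N^{-D}$, all $x,y$ satisfy
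$$|G_{xy}-m_{sc}\delta_{xy}|^2\le\frac{N^{\tau'}}{\eta\ell_\eta}\Big(1+\frac{|x-y|}{\ell_\eta}\Big)^{-1-\nu},\qquad \ell_\eta=\min(W\eta^{-1/\nu},N). \tag{2}$$
For $N\ge\xi$ we have $\eta\ell_\eta^\nu=W^\nu$ and $\eta\ell_\eta=(\eta\xi)^{1-1/\nu}$, so (2) gives (D). Normalizing the rows on $\mathbb Z_N$ instead of $\mathbb Z$ only rescales $H$ by $1+o(1)$.

For model (b), the local law of [ER], with Proposition 2.8 there, gives (2) with the exponent $-1-\nu$ replaced by any $-D$, provided $W^2\ge N^{1+c_0}$. Apply it, for small $\tau$, on a ring of $N'=\lfloor W^{2-\tau/4}\rfloor$ sites. Here $\ell_\eta\le W^{2-\tau/2}$. Cut off the column $Ge_y$ at distance $N'/4$ from $y$, and couple the matrices on $\mathbb Z_{N'}$ and $\mathbb Z_N$ to agree within distance $N'/3$ of $y$. The resulting vector $v$ satisfies $\|(H_{\mathbb Z_N}-E-i\eta)v-e_y\|\le W^{-100}$. It is therefore within $W^{-98}$ of the resolvent column on $\mathbb Z_N$. A union bound over $y$ gives (D). ∎

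## 2. Preliminaries

Put $a=\nu-1$ and $\gamma=a/100$. We write $\chi_Z$ for the projection onto a set $Z$ of sites and $\|\cdot\|_2$ for the Hilbert–Schmidt norm. Inner products are antilinear in the first argument.

Let $H^\ell$ be $H$ with the entries $|x-y|>\ell$ deleted. For such a range $\ell$ we always write
$$Q=\ell/\xi .$$
We assume that $Q\ge W^\varepsilon$, that $Q$ exceeds a large constant, and that $|E|\le\ell$. Thus $\ell\le Q^C$, and powers of $\log\ell$ are small compared with powers of $Q$. *Negligible* means $O(\ell^{-D})$ for every $D$.

An *admissible* matrix is $H_\Lambda^\ell$, with $\ell\le\infty$ and $|\Lambda|\ge W$, or the direct sum of its restrictions to a partition of $\Lambda$ into intervals of at least $W$ sites. Each such interval can be divided into *cells*, meaning subintervals with between $W/2$ and $W$ sites. By (1), an admissible matrix is the sum of $c\bigoplus_IV_I$ and an independent matrix, where the $V_I$ are independent normalized GOE or GUE matrices on the cells.

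**Lemma 1.** Let $H$ be admissible on $n$ sites, and let $Z$ be a disjoint union of cells.

- (a) The number $\mathcal N$ of eigenvalues in an interval of length $s$ satisfies $\mathbb E\mathcal N\le Cns$ and $\mathbb E\mathcal N(\mathcal N-1)\le(Cns)^2$.
- (b) If $B$ is deterministic and diagonal with $\operatorname{Im}B\le0$, then $\mathbb E\operatorname{Tr}\chi_Z\operatorname{Im}(H+B)^{-1}\le C|Z|$.
- (c) $\mathbb P\big(\operatorname{Tr}\chi_Z|H-E|^{-1}>\lambda|Z|\log n\big)\le C/\lambda+C/n$.
- (d) The density $\rho(\cdot\,;F)$ is bounded by $C$ and is $C\sqrt{Wn}$-Lipschitz.

*Proof.* Part (a) is [PSSS, Theorems 2 and 3], where it is proved for $\bigoplus V_I$ plus any deterministic matrix of the same symmetry class.

For (b), we may assume that $Z$ is one cell and, by Fatou's lemma, that $\operatorname{Im}B\le-\eta_0<0$. By Schur's formula the block of the inverse on $Z$ is $(cV_Z+X-iY-i\eta_0)^{-1}$, with $X=X^*$ and $Y\ge0$ independent of $V_Z$. This is the mean of $(cV_Z+X+tY-i\eta_0)^{-1}$ over a standard Cauchy variable $t$. Now use the one-cell case of [PSSS].

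By (b), $\mathbb E\operatorname{Tr}\chi_Z\mathbf 1(|H-E|\le s)\le Cs|Z|$. Summing over dyadic $s\in[n^{-2},1]$, and using (a) to exclude eigenvalues within $n^{-2}$ of $E$, gives (c).

For (d) we argue as in [FZ]. The variable $n^{-1}\operatorname{Tr}H$ is independent of the traceless part of $H$ and has variance $\sigma^2\ge(AWn)^{-1}$. So $\rho(\cdot\,;F)$ is the convolution of a positive measure with the Gaussian density $p_\sigma$, and it is bounded by (a). Finally, $|p_\sigma'|\le C\sigma^{-1}p_\sigma*p_\sigma$. ∎

**Lemma 2 (long hops).** Let $H^\ell$ be admissible on $n$ sites, with $\ell\le n\le\ell Q^{10\gamma}$. Let $\ell<\ell'\le\infty$ and $V=H^{\ell'}-H^\ell$. With probability at least $1-CQ^{-10\gamma}$, for all $\eta\ge0$ the resolvent $G=(H^\ell-E-i\eta)^{-1}$ satisfies
$$(H^{\ell'}-E-i\eta)^{-1}=\sum_{k\ge0}(-GV)^kG,\qquad\|(GV)^kG\|_2\le Q^{-20\gamma k}\|G\|\quad(k\ge1).$$

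*Proof.* Put $R=|H^\ell-E|^{-1/2}$. The matrix $V$ is independent of $R$, and its entries have variance at most $A\ell^{-2}Q^{-a}$. Hence
$$\mathbb E\big[\|RVR\|_2^2\mid R\big]\le2A\ell^{-2}Q^{-100\gamma}(\operatorname{Tr}R^2)^2 .$$
Lemma 1(c) with $\lambda=Q^{10\gamma}$ and Markov's inequality give $\|RVR\|_2\le Q^{-20\gamma}$ with the stated probability. Since $|G|^{1/2}$ is $R$ times a commuting contraction, the same bound holds for $|G|^{1/2}V|G|^{1/2}$. Now write $G=|G|^{1/2}U|G|^{1/2}$ with $U$ unitary. ∎

**Lemma 3 (matching).** Let $H,H'$ be admissible matrices on the same $n$ sites, with resolvents $G,G'$ at $E$. Suppose $\mathbb P(\|G-G'\|>\delta n)\le\delta$. Then, for every compactly supported Lipschitz function $\varphi$,
$$\mathbb E\Big|\sum_k\varphi(n(\lambda_k-E))F(u_k)-\sum_k\varphi(n(\lambda'_k-E))F(u'_k)\Big|\le C_\varphi\delta^{1/4}.$$
Consequently $|\rho_H(E;F)-\rho_{H'}(E;F)|\le C\delta^{1/4}+C\sqrt{W/n}$.

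*Proof.* Let $\operatorname{supp}\varphi\subset[-R,R]$ and $\mu_k=n(\lambda_k-E)$. We may assume that $\delta$ is small. By Lemma 1(a), with probability $1-C_R\sqrt\delta$ we have $\|G-G'\|\le\delta n$ and no two $\mu_k\in[-2R,2R]$ lie within $\sqrt\delta$ of each other.

On this event the ordered eigenvalues $1/\mu_k$ and $1/\mu'_k$ of $G/n$ and $G'/n$ differ by at most $\delta$. For an index that contributes to either sum, $1/\mu_k$ is separated from the other eigenvalues of $G/n$ by $c_R\sqrt\delta$. Thus $\|u_k-u_k'\|\le C_R\sqrt\delta$ for a suitable choice of phases. Both $F$ and $x\mapsto\varphi(1/x)$ are Lipschitz, so the sums differ by at most $C_\varphi\sqrt\delta\,\#\{k:|\mu_k|\le2R\}$.

Off this event, use Cauchy–Schwarz and Lemma 1(a). The last claim follows from Lemma 1(d). ∎

## 3. From one scale to all scales

An interval $J$ is **opaque**, for the range $\ell$ and energy $E$, if it contains an interval $M$ of $\ell$ sites such that
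$$\|\chi_M\psi\|\le\ell^{-14}\|\psi\|$$
whenever $\psi\in\mathbb C^J$ and $(H_J^\ell-E)\psi$ is supported in the first $\ell$ and last $\ell$ sites of $J$. This event depends only on $H_J$. An interval that contains an opaque interval is opaque.

The range $\ell$ is **insulating** at $E$ if an interval of $\lfloor\ell Q^\gamma\rfloor$ sites is opaque with probability at least $1/2$.

**Lemma 4.** Let $\ell$ be insulating, $|\Lambda|\le\ell^2$ and $G=(H^\ell_\Lambda-E)^{-1}$. With probability at least $1-C/\ell$,
$$\|G\|\le\ell^{10},\qquad|G_{xy}|\le e^{-Q^\gamma}\quad\text{for }|x-y|\ge\ell Q^{3\gamma}.$$

*Proof.* Put $T=\lfloor\ell Q^{2\gamma}\rfloor$. With the stated probability the following hold:

- $\|H^\ell_\Lambda\|\le\ell^2$;
- the resolvents at $E$ of $H_\Lambda^\ell$ and of its restrictions to all arcs have norm at most $\ell^{10}$;
- every arc of $T$ sites contains an opaque interval.

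The second follows from the classical Wegner estimate, since the diagonal entries have density at most $C\sqrt W$. The third follows from the independence of disjoint intervals.

Let $\psi=Ge_y$ and $Y_k=\{x:|x-y|>kT\}$. Each component of $Y_{k+1}$ lies in an arc $Y\subset Y_k$ that is bounded by ends of $\Lambda$ or by the sets $M$ of opaque intervals in $Y_k\setminus Y_{k+1}$. At most two such sets are needed in total, and $\|\chi_M\psi\|\le\ell^{-14}\|\chi_{Y_k}\psi\|$ for each. Since
$$\chi_Y\psi=-(H_Y^\ell-E)^{-1}\chi_YH^\ell\sum_M\chi_M\psi,$$
we get $\|\chi_{Y_{k+1}}\psi\|\le2\ell^{-2}\|\chi_{Y_k}\psi\|$. Iterate this bound. ∎

**Lemma 5.** If $\ell$ is insulating, so is every integer $\ell'\in[\ell Q^{3\gamma},\ell Q^{7\gamma}]$.

*Proof.* Let $J$ have $\lfloor\ell'(\ell'/\xi)^\gamma\rfloor\le\ell Q^{9\gamma}$ sites. With probability at least $1/2$, the conclusions of Lemmas 2 and 4 hold on $J$, and $\|H_J^\ell\|,\|V\|\le\ell^2$.

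In the series of Lemma 2, the terms with $k\ge k_0=\lceil\log^2\ell\rceil$ have a negligible sum. In the remaining terms, delete the entries of $G$ with $|x-y|>\ell'$. The error is at most $\ell^{Ck_0}e^{-Q^\gamma}$, which is negligible, and the resulting matrices have range at most $2k_0\ell'$.

Thus $(H_J^{\ell'}-E)^{-1}$ is negligible between the central $\ell'$ sites of $J$ and its first and last $\ell'$ sites. Applying it to $(H_J^{\ell'}-E)\psi$ shows that $J$ is opaque. ∎

**Proposition 6.** Let $Q_*\ge W^\varepsilon$ be large. Suppose that every $\ell$ with $Q_*\le Q\le Q_*^2$ is insulating at $E$.

- (a) Let $r\ge\xi Q_*^2$ and $F\in\{1,D_r\}$. Any two finite domains with at least $r$ sites satisfy $|\rho_\Lambda(E;F)-\rho_{\Lambda'}(E;F)|\le C(\xi/r)^c$. Every finite domain satisfies $\rho_\Lambda(E;D_r)\le C(\xi/r)^c$.
- (b) For compactly supported Lipschitz $\varphi\ge0$, as $|\Lambda|/\xi\to\infty$ with $|\Lambda|\ge\xi Q_*^2$,
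$$\mathbb Ee^{-\Pi_\Lambda(\varphi)}=\exp\Big(-\rho_\Lambda(E)\int(1-e^{-\varphi})\Big)+o(1).$$
- (c) If the hypothesis holds for all $E$ in an open interval, then $H_{\mathbb Z}$ almost surely has pure point spectrum there.

*Proof.* By Lemma 5 and induction, every $\ell\ge\xi Q_*$ is insulating.

*Cutting the domain.* Let $n=|\Lambda|$ and $P=n/\xi\ge Q_*^2$. Put $\ell=\lceil\xi P^{1/(1+9\gamma)}\rceil$, so that $n\asymp\ell Q^{9\gamma}$. Take any integer $m$ with
$$\xi P^{1-4\gamma}\le m\le\xi P^{1-\gamma}. \tag{3}$$
Then $m\ge\ell Q^{9\gamma/2}$. Partition $\Lambda$ into intervals $J_i$ of $m$ sites, except for one with between $m$ and $2m$ sites. We compare the resolvents at $E$ along the chain
$$H_\Lambda,\qquad H_\Lambda^\ell,\qquad\bigoplus_iH^\ell_{J_i},\qquad H'=\bigoplus_iH_{J_i}.$$
By Lemmas 1(a) and 2, the first and last steps change the resolvent by at most $nQ^{-\gamma}$, with probability $1-CQ^{-\gamma}$.

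For the middle step, let $Z$ be the set of sites within $2\ell Q^{3\gamma}$ of a cut, so that $|Z|\le CnQ^{-3\gamma/2}$. By the resolvent identity and Lemma 4, the difference $X$ of the two resolvents equals $\chi_ZX\chi_Z$ up to a negligible error. Each of the two resolvents satisfies $\|\chi_ZG\chi_Z\|\le\operatorname{Tr}\chi_Z|G|$. By Lemma 1(c), this is at most $nQ^{-\gamma/2}$ with probability $1-CQ^{-\gamma/2}$.

So Lemma 3 applies to $H_\Lambda$ and $H'$ with $\delta=CQ^{-\gamma/2}$. The eigenvectors of $H'$ are those of the $H_{J_i}$, and $D_r$ takes the same value on them in $J_i$ as in $\Lambda$. Therefore
$$|\rho_\Lambda(E;F)-\rho_{[1,m]}(E;F)|\le CP^{-c}.$$

*Part (a).* Two domains with $P\le P'\le P^{1+2\gamma}$ have a common $m$ satisfying (3). Summing the errors over the scales $P^{(1+2\gamma)^k}$ proves the first claim. For the second, note that $D_r$ vanishes on domains with at most $\lceil r\rceil$ sites.

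*Part (b).* This is Minami's argument [Mi]. The rescaled process of $H'$ is a sum of independent processes $\Pi_i$. By Lemma 1(a),
$$\mathbb E\big(1-e^{-\Pi_i(\varphi)}\big)=\mathbb E\Pi_i(1-e^{-\varphi})+O(m^2/n^2)=O(m/n).$$
Take the product over $i$, and use Lemmas 1(d) and 3.

*Part (c).* Let $\theta_k(x)=(1-|x|/k)_+$. Since $\nu>1$, we have $\mathbb E\|[H_{\mathbb Z},\theta_k]\|_2^2\to0$. If $H_{\mathbb Z}^*u=\pm iu$, then $\langle u,\theta_ku\rangle\le\|[H_{\mathbb Z},\theta_k]\|\,\|u\|^2$, so almost surely $u=0$. Thus $H_{\mathbb Z}$ is essentially self-adjoint on finitely supported vectors.

Couple $H_{\mathbb Z_N}$ to agree with $H_{\mathbb Z}$ on $[-N/4,N/4]$. Along a subsequence there is almost surely strong resolvent convergence, so the spectral measures $\mu_N$ of $e_0$ converge weakly to the spectral measure $\mu$ for $H_{\mathbb Z}$.

Let $\mu_N^\delta$ consist of the atoms of $\mu_N$ of mass less than $\delta$. There are at most $1/\delta$ other atoms, so their vague limit points are purely atomic. Hence $\mu_{\rm cont}(\varphi)\le\liminf\mu_N^\delta(\varphi)$ for continuous $\varphi\ge0$ with compact support in the given interval. By translation invariance and (a),
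$$\mathbb E\mu_N^\delta(\varphi)\le\frac1N\mathbb E\sum_k\varphi(\lambda_k)\big(D_r(u_k)^2+(2r+1)\delta\big)\le C_\varphi\big((\xi/r)^c+r\delta\big).$$
Apply Fatou's lemma, and let $\delta\to0$ and then $r\to\infty$. The same argument applies to every $e_x$. ∎

## 4. The initial scale: proof of Theorem 2

We may assume $\varepsilon\le1/100$.

**Proposition 7.** Under the hypotheses of Theorem 2, for large $W$, every $\ell$ with $W^\varepsilon\le Q\le W^{2\varepsilon}$ is insulating at every $|E|\le2-\kappa$.

Propositions 6 and 7 give Theorem 2, with $2\varepsilon$ in place of $\varepsilon$, once the intensity is identified. Take $N=\lceil\xi W^{2\varepsilon}\rceil$ and $\eta=W^\varepsilon/\xi$. By Proposition 6(a), Lemma 1(d) and (D), for $|\Lambda|\ge N$,
$$\rho_\Lambda(E)=\rho_{\mathbb Z_N}(E)+o(1)=\pi^{-1}\mathbb E\operatorname{Im}G_{00}+O\big(\eta\sqrt{WN}\log N\big)+o(1)=\rho_{sc}(E)+o(1).$$
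The last step uses $\xi\ge W^2$.

We now prove Proposition 7. "Whp" means with probability tending to one as $W\to\infty$, uniformly in the parameters. Set
$$L=\lfloor\ell Q^\gamma\rfloor,\qquad K=Q^{1/11},\qquad\eta=K/\xi,\qquad b=\lceil K\xi\rceil,$$
$$J=[1,L],\qquad H=H^\ell_J,\qquad z=E+i\eta,\qquad G_0=(H-z)^{-1}.$$
Let $B_1,\dots,B_n$ be consecutive blocks of $b$ sites in $[L/4,L/3]$, where now $n=\lfloor L/(13b)\rfloor\asymp K^{10}Q^\gamma$. Let $B_0$ and $B_{n+1}$ be the parts of $J$ to their left and right. Write $\chi_j=\chi_{B_j}$, $\chi_{>j}=\sum_{k>j}\chi_k$, and so on.

### 4.1 Locality in the presence of absorption

**Lemma 8.** Fix $c_0>0$. Whp $\|H\|\le\log\ell$, and the following hold for all $1\le i\le j\le n$, both for $G_0$ and for $G_0^*$.

- (a) $\eta\|\chi_{>j}G_0\chi_{[i,j)}\|_2\le K^{-a/3}$.
- (b) If $j-i\ge c_0n$, then $\chi_{>j}G_0\chi_{<i}$ is negligible.

*Proof.* Embed $J$ in $\mathbb Z_{2L}$. Choose $R\le Q^\gamma$ and a bounded integer $k_*$ with $R^{-k_*}=\eta$, and put $\eta_k=R^{-k}$ for $0\le k\le k_*$. Let $\widehat{\mathcal G}_k$ and $\mathcal G_k$ be the resolvents at $E+i\eta_k$ of the ring matrix and of its truncation $\mathcal H$ to range $\ell$.

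Whp $\|\mathcal H\|\le\log\ell$, by the noncommutative Khintchine inequality. By Lemma 2, whp
$$\eta_k\|\mathcal G_k-\widehat{\mathcal G}_k\|_2\le2Q^{-20\gamma}. \tag{4}$$
We also have whp
$$\eta_k^2\sum_{x,y}|\mathcal G_k(x,y)|^2\min(1,|x-y|/\ell)^2\le9Q^{-40\gamma}. \tag{5}$$
Indeed, (D) bounds the same sum for $\widehat{\mathcal G}_k$ by $CW^\tau Q^{\gamma-a}\log\ell$. Take $\tau$ small and use (4).

We upgrade (5) to exponential decay by a Combes–Thomas argument iterated in $k$. Fix $y$, let $\phi(x)=|x-y|/\ell$, and write $X^\lambda=e^{\lambda\phi}Xe^{-\lambda\phi}$ for complex $\lambda$. We claim that
$$\eta_k\|\mathcal G_k^\lambda\|\le2\qquad\text{for }|\lambda|\le r_k:=c\,3^{-k}/\log\ell. \tag{6}$$
The matrix $\mathcal H$ is block tridiagonal with respect to the level sets of $\lfloor\phi\rfloor$. So $\|\mathcal H^\lambda-\mathcal H\|\le C|\lambda|\log\ell$ for $|\lambda|\le1$, which proves (6) for $k=0$.

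Assume (6) for $k$. The analytic function $\eta_k(\mathcal G_k^\lambda-\mathcal G_k)$ has norm at most $3$ on the disc $|\lambda|\le r_k$. By (5), its norm is at most $6Q^{-20\gamma}$ on the imaginary diameter. The two-constants theorem on each half-disc bounds it by $CQ^{-10\gamma}$ for $|\lambda|\le r_k/3$.

With $\Delta=\eta_k-\eta_{k+1}$, we have
$$\mathcal G^\lambda_{k+1}=(1+i\Delta\mathcal G_k^\lambda)^{-1}\mathcal G_k^\lambda,\qquad\|(1+i\Delta\mathcal G_k)^{-1}\|=\|1-i\Delta\mathcal G_{k+1}\|\le R.$$
Since $RQ^{-10\gamma}\to0$, it follows that $\|\mathcal G_{k+1}^\lambda\|\le(1+o(1))R/\eta_k$. This proves (6) for $k+1$.

By (6), the entries of $\mathcal G_{k_*}$ at distances of order $L$ are negligible. By the resolvent identity, the rows and columns of $G_0$ indexed by $[L/4,L/3]$ therefore agree with those of $\mathcal G_{k_*}$ up to negligible errors. Part (a) now follows from (4) and from the following consequence of (D):
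$$\eta^2\|\chi_{>j}\widehat{\mathcal G}_{k_*}\chi_{[i,j)}\|_2^2\le W^{\tau+\nu}\sum_{d>b}d^{-\nu}\le CW^\tau K^{-a}.$$

For (b), let $M'$ be the central $\ell$ sites of $B_i\cup\dots\cup B_j$, and let $y$ lie to the left of $B_i$. The row estimate shows that $\chi_{M'}G_0e_y$ is negligible. On the set $Y$ of sites to the right of $M'$, the vector $G_0e_y$ equals $-(H_Y-z)^{-1}\chi_YH\chi_{M'}G_0e_y$, so it is negligible too. The same arguments apply to adjoints. ∎

### 4.2 Switching off the absorption

Let $t_0,\dots,t_{n+1}$ be independent of each other and of $H$, with Cauchy density $\eta/(\pi(t^2+\eta^2))$. Put $T=\sum_kt_k\chi_k$.

Whp $\max|t_k|\le n^2\eta$. For such $t$, the relative entropy of the law of $H+T$ with respect to that of $H$ is
$$\sum_k\frac{t_k^2|B_k|}{2S(0)}\le CWLn^4\eta^2\le CQ^6W/\xi\to0.$$
Hence
$$d_{\rm TV}(H+T,H)\to0. \tag{7}$$

For $0\le j\le n+2$ define
$$\Gamma_j=\eta\chi_{\ge j},\qquad G_j=\Big(H-E+\sum_{k<j}t_k\chi_k-i\Gamma_j\Big)^{-1}.$$
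These inverses exist almost surely, and $G_{n+2}=(H+T-E)^{-1}$. They satisfy
$$\operatorname{Im}G_j=G_j^*\Gamma_jG_j=G_j\Gamma_jG_j^*.$$

Fix a unit vector $f$ supported in the first $\ell$ sites of $J$, real in the real case. Define the absorbed current, its escaping part, and the backscattering amplitude:
$$y_j=\operatorname{Im}\langle f,G_jf\rangle=\eta\|\chi_{\ge j}G_jf\|^2=\eta\|\chi_{\ge j}G_j^*f\|^2,$$
$$\mathcal E_j=\eta\|\chi_{>j}G_jf\|^2+\eta\|\chi_{>j}G_j^*f\|^2,\qquad\beta_j=\frac\eta{y_j}\langle f,G_j\chi_jG_jf\rangle.$$
Set $\beta_j=0$ if $y_j=0$. Then $|\beta_j|\le1$. Let $\mathbb E_j$ denote expectation conditional on $H,t_0,\dots,t_{j-1}$.

**Lemma 9.** We have
$$\mathbb E_jy_{j+1}\le y_j,\qquad\mathbb E_j\sqrt{y_{j+1}}\le\big(1-|\beta_j|^2/8\big)\sqrt{y_j}. \tag{8}$$
For $i\le j$ and any matrix $X$ depending only on $H$,
$$\mathbb E_i\|X(G_j-G_i)f\|^{1/2}\le C\big(y_i\operatorname{Tr}X(\operatorname{Im}G_i)X^*\big)^{1/4}. \tag{9}$$

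*Proof.* As a function of $t_i,\dots,t_{j-1}$, the matrix $G_j$ is holomorphic on the product of the lower half-planes. Indeed, a null vector of $G_j^{-1}$ there would vanish on all blocks with index at least $i$, and would be a null vector of $G_i^{-1}$. Moreover $\operatorname{Im}G_j\ge0$ there, and $G_j=G_i$ when all these variables equal $-i\eta$. The Cauchy law is harmonic measure seen from $-i\eta$. So the mean boundary value of a nonnegative separately harmonic function is at most its value at that point. This gives the first inequality in (8).

For the second, assume $y_j>0$. Regard $\operatorname{Im}\langle f,G_{j+1}f\rangle/y_j$ as a function of $w=(t_j+i\eta)/(t_j-i\eta)$ in the unit disc. It is the Poisson integral of a probability measure $\mu$ on the circle, whose absolutely continuous part has density $y_{j+1}/y_j$. Differentiating at $w=0$ gives $|\widehat\mu(1)|=|\beta_j|$. Thus $\mu$ is at total variation distance at least $|\beta_j|/2$ from the uniform measure. Their Hellinger affinity, which is $\mathbb E_j\sqrt{y_{j+1}/y_j}$, is therefore at most $(1-|\beta_j|^2/4)^{1/2}$.

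Inequality (9) is a form of Kolmogorov's inequality for conjugate functions. For a vector $u$, let $h=\langle u,G_ju\rangle-\operatorname{Re}\langle u,G_iu\rangle$. The function $\operatorname{Re}\big[(h/i)^{1/2}\big]\ge|h/2|^{1/2}$ is separately harmonic. Hence
$$\mathbb E_i|\langle u,(G_j-G_i)u\rangle|^{1/2}\le C\langle u,\operatorname{Im}G_i\,u\rangle^{1/2}.$$
Polarize with $u=\lambda v+\omega f/\lambda$, where $\omega^4=1$, and optimize over $\lambda>0$. This gives
$$\mathbb E_i|\langle v,(G_j-G_i)f\rangle|^{1/2}\le C\big(y_i\langle v,\operatorname{Im}G_i\,v\rangle\big)^{1/4}.$$
Finally, take $v=X^*\zeta$ and average over a standard complex Gaussian vector $\zeta$. ∎

**Lemma 10 (little current escapes).** Fix $c_0>0$. If $1\le i\le j\le n$ and $j-i\ge c_0n$, then whp
$$\mathcal E_j\le\theta_i:=K^{-a/3}y_i+\ell^{-100}.$$

*Proof.* The vector
$$\phi=(H-z)G_jf=f-\sum_{k<j}(t_k+i\eta)\chi_kG_jf$$
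is supported to the left of $B_j$, and $G_jf=G_0\phi$. If $X=X\chi_{\ge i}$, then $X(H-z)=XG_i^{-1}$. Also $G_i^{-1}(\operatorname{Im}G_i)(G_i^{-1})^*=\Gamma_i$. So (9), applied to $X(H-z)$, gives
$$\mathbb E_i\|X(\phi-f)\|^{1/2}\le C\big(\eta y_i\|X\|_2^2\big)^{1/4}. \tag{10}$$
This also holds with $i=0$ and $X=1$. Since $\eta y_0\le1$, we get $\|\phi\|\le\ell$ whp. By Lemma 8(b), $\chi_{>j}G_0\chi_{<i}\phi$ is then negligible.

The rest of $\chi_{>j}G_jf$ is $X\phi$, where $X=\chi_{>j}G_0\chi_{[i,j)}$ and $Xf=0$. By (10), Lemma 8(a) and Markov's inequality, whp $\eta\|X\phi\|^2\le K^{-a/2}y_i$. The term containing $G_j^*$ is treated in the same way, after replacing $(H,E,t)$ by $(-H,-E,-t)$. ∎

### 4.3 Backscattering

**Lemma 11.** For $1\le j\le n$, the event $\mathcal B=\{y_j>0,\ \mathcal E_j\le y_j/2,\ |\beta_j|\le K^{-4}\}$ has probability at most $C/K$.

*Proof.* Condition on $t$, drop the index $j$, and put $\delta=K^{-4}$. We vary only the entries of $H$ inside $B_j$. Neither the existence of $G$ nor the condition $y>0$ depends on these entries, because each fails only through a vector that vanishes on $B_j$. So assume $y>0$, and define
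$$p=\sqrt{\eta/y}\,\chi Gf,\qquad q=\sqrt{\eta/y}\,\chi G^*f,\qquad g=\eta\chi G\chi.$$
Then $\|p\|,\|q\|\le1$ and $\beta=\langle q,p\rangle$. Also $\operatorname{Im}g\ge g^*g$, so $\|g\|\le1$.

From $G-G^*=2iG^*\Gamma G$ and Cauchy–Schwarz,
$$\big|\|p\|^2-\beta\big|=\frac{2\eta}y\big|\langle\Gamma^{1/2}Gf,\Gamma^{1/2}G\chi Gf\rangle\big|\le2\big(\operatorname{Im}\langle p,gp\rangle\big)^{1/2}.$$
Therefore
$$\|p\|^2,\|q\|^2\ge\tfrac12,\qquad\operatorname{Im}\langle p,gp\rangle\ge\tfrac1{64}\qquad\text{on }\mathcal B. \tag{11}$$

Put $m=\langle f,Gf\rangle$ and $U=y\beta$, so that $y=\operatorname{Im}m$. Perturb $H$ by $sX$, with $X$ Hermitian and supported in $B_j$, and let $\sigma=s/\eta$. Then
$$\partial_Xm=-\sigma y\langle q,Xp\rangle,\qquad\partial_XU=-\sigma y\langle q,(Xg+gX)p\rangle. \tag{12}$$

*Complex case.* Take $\sigma=K^{-3}$. The lower bound on the profile gives $S(r)\ge cK^{-3}\xi^{-2}\ge s^2$ for $r<b$. So $H$ has an independent summand $sV$, where $V$ is a standard Gaussian element of the Euclidean space of Hermitian matrices on $B_j$. We differentiate in $V$.

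By (12), $|\nabla m|+|\nabla U|\le3\sigma y$. The second derivatives of $m$ and $U$ in directions $X,Y$ are sums of at most six terms $\sigma^2y\langle u,XZYv\rangle$, possibly with $X,Y$ interchanged. Here $\|u\|,\|v\|\le1$ and $Z\in\{g,g^2\}$. Each such bilinear form has Hilbert–Schmidt norm at most $\sigma^2y\|g\|_2$. Consequently
$$|\nabla\beta|\le C\sigma,\qquad\|\nabla^2\beta\|_2\le C\sigma^2(1+\|g\|_2).$$
By Lemma 1(b), $\mathbb E\|g\|_2^2\le\mathbb E\operatorname{Tr}\operatorname{Im}g\le C\eta b\le CK^2$.

Let $h$ be the real or imaginary part of $\beta$, and let $\mathcal L$ be the Ornstein–Uhlenbeck generator in $V$. Then
$$\mathbb E(\mathcal Lh)^2=\mathbb E|\nabla h|^2+\mathbb E\|\nabla^2h\|_2^2\le C\sigma^2.$$
Integrating by parts with $\Phi(x)=\max(-\delta,\min(x,\delta))$ gives
$$\mathbb E\big[\mathbf 1_{|h|\le\delta}|\nabla h|^2\big]=-\mathbb E[\Phi(h)\mathcal Lh]\le C\delta\sigma.$$

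On the other hand, $|\nabla U|=\sigma y\|gpq^*+pq^*g\|_2$. Test this matrix against $p$ and $q$, and take imaginary parts. On $\mathcal B$, (11) gives
$$|\nabla U|\ge\sigma y\,\big|\langle p,gp\rangle\|q\|^2+\|p\|^2\langle q,gq\rangle\big|\ge\sigma y/128.$$
Hence $|\nabla\beta|\ge\sigma(1/128-\delta)$ on $\mathcal B$, and $\mathbb P(\mathcal B)\le C\delta/\sigma=C/K$.

*Real case.* Now $q=\bar p$ and $g=g^T$. Divide $B_j$ into at most $2b/W$ cells $I$, and take $s=(AW)^{-1/2}$. Then $H$ has independent summands $sV_I$, where $V_I$ is standard Gaussian in the space of real symmetric matrices on $I$. Let $p'=gp$. By (12),
$$|\nabla_Iy|\le\sigma y\|p_I\|^2,\qquad|\nabla_IU|=\sigma y\|p_Ip_I'^{\,T}+p'_Ip_I^T\|_2\ge\sigma y\|p_I\|\|p'_I\|.$$
Thus, by (11),
$$\sum_I|\nabla_I\beta|\ge\sigma\big(|\langle p,gp\rangle|-\delta\big)\ge\sigma/100\qquad\text{on }\mathcal B. \tag{13}$$

For an upper bound we use Kane's rotation argument [Ka]. Fix $I$ and a unit vector $v\in\mathbb R^I$. Let $X$ be the projection of $V_I$ onto the subspace $\{vw^T+wv^T:w\in\mathbb R^I\}$. Replace $X$ by $X\cos\vartheta+X'\sin\vartheta$, with $X'$ an independent copy. This preserves the law.

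Matrices in this subspace have rank at most two. So $h=\operatorname{Re}\beta$ or $\operatorname{Im}\beta$ is a ratio of trigonometric polynomials in $\vartheta$ whose degrees are bounded by an absolute constant. Unless it is constant, it takes each value a bounded number of times. Hence
$$\int_0^{2\pi}\mathbf 1_{|h|\le\delta}|\partial_\vartheta h|\,d\vartheta\le C\delta.$$
The velocity $-X\sin\vartheta+X'\cos\vartheta$ is standard Gaussian in the subspace and independent of the position. The projection of the symmetric matrix $\nabla_Ih$ onto the subspace has norm at least $\|(\nabla_Ih)v\|$. Taking expectations gives $\mathbb E[\mathbf 1_{|h|\le\delta}\|(\nabla_Ih)v\|]\le C\delta$. Averaging over $v$ on the sphere gives
$$\mathbb E\big[\mathbf 1_{|h|\le\delta}|\nabla_Ih|\big]\le C\delta\sqrt W.$$
Sum over the cells and use (13). We obtain $\mathbb P(\mathcal B)\le C\delta b/(\sigma\sqrt W)\le C\delta b\eta\le CK^{-2}$. ∎

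### 4.4 Proof of Proposition 7

Fix a constant integer $k_1$ with $K^{-k_1a/6}\le\ell^{-200}$, and put $n_1=\lfloor n/(2k_1)\rfloor\ge K^{10}$. Let $i\ge1$ and $i'=i+2n_1\le n+1$. We claim that whp
$$y_{i'}\le K^{-a/6}y_i+\ell^{-99}. \tag{14}$$

By Lemmas 10 and 11, each $j\in[i+n_1,i')$ whp satisfies $y_j\le2\theta_i$ or $|\beta_j|>K^{-4}$. By Markov's inequality, whp at least half of these indices do. So whp either $y_j\le2\theta_i$ for some $j\in[i,i')$, or $\sum_{i\le j<i'}|\beta_j|^2\ge K$.

For the first alternative, (8) and optional stopping give
$$\mathbb P\Big(\min_{i\le j<i'}y_j\le2\theta_i,\ y_{i'}>K^{a/6}\theta_i\Big)\le2K^{-a/6}.$$
For the second, (8) shows that $\sqrt{y_j}\exp\big(\frac18\sum_{i\le k<j}|\beta_k|^2\big)$ is a supermartingale. Hence
$$\mathbb P\Big(\sum_{i\le j<i'}|\beta_j|^2\ge K,\ y_{i'}>y_i/K\Big)\le\sqrt K\,e^{-K/8}.$$
This proves (14).

Since $\mathbb Ey_1\le1/\eta\le\ell$, whp $y_1\le\ell^2$. Applying (14) $k_1$ times gives $y_{j_*}\le\ell^{-98}$ whp, where $j_*=1+2k_1n_1\le n+1$.

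Let $M\subset B_{n+1}$ consist of $\ell$ central sites of $J$. Then $\|\chi_MG_{j_*}f\|^2\le y_{j_*}/\eta$ and $\operatorname{Tr}\chi_M\operatorname{Im}G_{j_*}\le\ell/\eta$. By (9), whp $\|\chi_MG_{n+2}f\|\le\ell^{-40}$. By (7), whp
$$\|\chi_M(H-E)^{-1}f\|\le\ell^{-40}.$$

This estimate is uniform in $f$. Choose $f$ uniformly on the unit sphere of the first $\ell$ sites. Its inner product with any given unit vector on those sites is whp at least $1/\ell$ in modulus. Hence whp $\|\chi_M(H-E)^{-1}\chi_{[1,\ell]}\|\le\ell^{-39}$. By reflection, the same holds for the last $\ell$ sites. Since whp $\|H-E\|\le\ell$, the interval $J$ is whp opaque. ∎

## 5. Every bandwidth: proof of Theorem 3

We may assume $\nu\le2$. Then (1) holds with $W=1$ and some $A$, so $\xi=1$ and $Q=\ell$. By Proposition 6, it suffices to show that all large $\ell$ are insulating, locally uniformly in $E$. We use rare weak cuts, in the spirit of Simon and Spencer [SS] and of [JM, JS].

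For an interval $I$ and $x\in I$, let $d_x=\operatorname{dist}(x,I^c)$ and $w_x=d_x^{-1-a/4}$. We regard these weights as diagonal matrices.

**Lemma 12.** There is a constant $C_0$, depending only on $\nu$ and $S(0)$, such that for any fixed off-diagonal entries the matrix $g_I=w^{1/2}(H_I^\ell-E)^{-1}w^{1/2}$ satisfies $\mathbb P(\operatorname{Tr}|g_I|\le C_0)\ge1/2$.

*Proof.* Let $v_x=d_x^{-1-a/8}$ and $h=v^{1/2}(H_I^\ell-E)^{-1}v^{1/2}$. Let $\mathcal N(\cdot)$ count the eigenvalues at or below $E$. By the Birman–Schwinger principle, the number of eigenvalues of $h$ with modulus greater than $\lambda$ is at most
$$\mathcal N(H_I^\ell-v/\lambda)-\mathcal N(H_I^\ell+v/\lambda).$$
As a function of one diagonal entry, $\mathcal N$ is monotone with total variation at most one. Shifting the diagonal entries one at a time therefore bounds the mean of this difference by $C\sum_xv_x/\lambda\le C/\lambda$.

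Let $p=32/a$ and $p'=p/(p-1)>1$. The last bound gives $\mathbb P(\|h\|>\lambda)\le C/\lambda$ and $\mathbb E\operatorname{Tr}|h|^{p'}\mathbf 1(|h|\le\lambda)\le C\lambda^{p'-1}$. So the Schatten norm $\|h\|_{p'}$ is bounded by a constant with probability at least $1/2$. Finally, $g_I=d^{-a/16}hd^{-a/16}$ and $\|d^{-a/16}\|_p^p=\sum_xd_x^{-2}\le4$. Hölder's inequality completes the proof. ∎

Define $\delta$ by $4\delta C_0=e^{-200/\gamma}$, and fix $\ell_1$ with $A\ell_1^{-a/2}\le\delta^2$. Call an entry *short* if $1\le|x-y|\le\ell_1$. Call a cut between neighbouring sites *weak* if the short entries crossing it satisfy $\sum|H_{xy}|^2\le\delta^2\ell_1^{-3}$. A cut is weak with a positive probability independent of $\ell$. Cuts more than $\ell_1$ apart are independent.

Let $J$ have $\lfloor\ell^{1+\gamma}\rfloor$ sites. With probability $1-o(1)$, every stretch of $\ell$ sites of $J$ contains a weak cut. Condition on short entries for which this holds. Choose weak cuts in $J$ at spacings between $2\ell$ and $3\ell$. Collect the resulting segments into at least $c\ell^\gamma/\log\ell$ disjoint groups of $2k+1$ consecutive segments, where $k=\lceil(\gamma/10)\log\ell\rceil$.

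Only adjacent segments $I,I'$ are coupled by $H^\ell$. Write their coupling as $w^{1/2}\Xi_{II'}w^{1/2}$. For $x\in I$ and $y\in I'$ we have $w_xw_y\ge|x-y|^{-2-a/2}$. So $\Xi_{II'}$ is a fixed matrix of Hilbert–Schmidt norm at most $\delta$, plus a matrix of independent centred entries with variances at most $\delta^2$.

Condition also on the entries inside the segments. If $\operatorname{Tr}|g_I|$ and $\operatorname{Tr}|g_{I'}|$ are at most $C_0$, then $\||g_I|^{1/2}\Xi_{II'}|g_{I'}|^{1/2}\|_2^2$ has conditional mean at most $2\delta^2C_0^2$. Thus
$$\big\||g_I|^{1/2}\Xi_{II'}|g_{I'}|^{1/2}\big\|\le2\delta C_0 \tag{15}$$
with conditional probability at least $1/2$, independently for different cuts.

Call a group *good* if $\operatorname{Tr}|g_I|\le C_0$ on each of its segments and (15) holds at each of its cuts. Given the short entries, the groups are independent, and each is good with probability at least $2^{-4k-1}\ge\ell^{-\gamma/2}$. So a good group exists with probability $1-o(1)$.

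On a good group, let $g=\bigoplus_Ig_I$, and let $\Xi$ be the Hermitian matrix assembled from the $\Xi_{II'}$. Then $\||g|^{1/2}\Xi|g|^{1/2}\|\le e^{-200/\gamma}$. The resolvent of the group at $E$ is the convergent series
$$w^{-1/2}\sum_{m\ge0}g(-\Xi g)^m\,w^{-1/2}.$$
Only terms with $m\ge k$ connect the two end segments to the central one. That block of the resolvent therefore has norm at most $C\ell^2e^{-200k/\gamma}\le C\ell^{-18}$.

With probability $1-o(1)$ we also have $\|H_J^\ell-E\|\le\ell^2$. Then the good group is opaque, and so is $J$. Thus every large $\ell$ is insulating, and Theorem 3 follows. ∎

## References

- [AM] M. Aizenman, S. Molchanov, Localization at large disorder and at extreme energies: an elementary derivation, *Comm. Math. Phys.* 157 (1993).
- [Dr] R. Drogin, Localization of one-dimensional random band matrices, arXiv:2508.05802.
- [ER] L. Erdős, V. Riabov, The zigzag strategy for random band matrices, arXiv:2506.06441.
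- [FS] J. Fröhlich, T. Spencer, Absence of diffusion in the Anderson tight binding model for large disorder or low energy, *Comm. Math. Phys.* 88 (1983).
- [FYY] J. Fan, F. Yang, J. Yin, Localization lengths of power-law random band matrices, arXiv:2604.12248.
- [FZ] J. Fan, G. Zou, Poisson statistics of one-dimensional random band matrices, arXiv:2609.23389.
- [GR] P. Ghosal, G. Remy, Quantum unique ergodicity and the critical crossover for 1-d Gaussian band matrices, arXiv:2611.15085.
- [JM] V. Jakšić, S. Molchanov, Localization for one dimensional long range random Hamiltonians, *Rev. Math. Phys.* 11 (1999).
- [JS] H. Jiang, Y. Shi, All-disorder localization for the one-dimensional Anderson model with power-law hopping, arXiv:2611.02724; see also arXiv:2612.05335.
- [Ka] D. Kane, The Gaussian surface area and noise sensitivity of degree-$d$ polynomial threshold functions, *Comput. Complexity* 20 (2011).
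- [KK] A. Khorunzhy, W. Kirsch, On asymptotic expansions and scales of spectral universality in band random matrix ensembles, *Comm. Math. Phys.* 231 (2002).
- [Ll] P. Lloyd, Exactly solvable model of electronic states in a three-dimensional disordered Hamiltonian, *J. Phys. C* 2 (1969).
- [M+] A. Mirlin, Y. Fyodorov, F.-M. Dittes, J. Quezada, T. Seligman, Transition from localized to extended eigenstates in the ensemble of power-law random banded matrices, *Phys. Rev. E* 54 (1996).
- [Mi] N. Minami, Local fluctuation of the spectrum of a multidimensional Anderson tight binding model, *Comm. Math. Phys.* 177 (1996).
- [PSSS] R. Peled, J. Schenker, M. Shamis, S. Sodin, On the Wegner orbital model, *Int. Math. Res. Not.* (2019), arXiv:1608.02922.
- [Sc] J. Schenker, Eigenvector localization for random band matrices with power law band width, *Comm. Math. Phys.* 290 (2009).
- [SS] B. Simon, T. Spencer, Trace class perturbations and the absence of absolutely continuous spectra, *Comm. Math. Phys.* 125 (1989).
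- [vSW] P. von Soosten, S. Warzel, The phase transition in the ultrametric ensemble and local stability of Dyson Brownian motion, *Electron. J. Probab.* 23 (2018).
- [YY] H.-T. Yau, J. Yin, Delocalization of one-dimensional random band matrices, arXiv:2501.01718.
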